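\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks

\begin{document}
\title{Implosion of two-dimensional viscous compressible flows\\ under a subcritical force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct finite-time singularities for the 2-D compressible Navier-Stokes equations with pressure $A\rho^\gamma$, where $\gamma$ equals $1$ or is close to $1$. The shear viscosity is constant. The second viscosity is constant or grows like $\rho^\beta$ with any $\beta<\frac12$. The initial data are smooth, and there is no vacuum and no boundary. The external force is smooth except at the singular point and is arbitrarily small in $L^1_tC^\nu_x$, a subcritical norm. The density blows up like $(T-t)^{-\kappa}$, with $\kappa$ as close to $2$ as we wish. The collapse is driven by spiral shear layers, which turn the energy of swirl into inward thrust. The problem with a smooth force, or with no force, remains open.
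\end{abstract}

\section{Introduction}
We study singularities of the system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+\mathrm{div}(\rho u)=0,\\
(\rho u)_t+\mathrm{div}(\rho u\otimes u)+\nabla P=\mu\Delta u+\nabla((\mu+\lambda(\rho))\mathrm{div}u)+\rho f
\end{array}\right.
\end{equation}
in $\mathbb{R}^2$, with $(\rho,u)\to(\tilde\rho,0)$ at infinity and $\tilde\rho>0$. The unknowns are the density $\rho$ and the velocity $u$. The pressure is $P=P(\rho)$, and $f$ is the external force per unit mass.

The central question about (\ref{NS}) is whether viscosity keeps the density from concentrating. It does when the energy is small, as shown by Zhang-Fang \cite{ZF} following Hoff \cite{Hoff}. It also does, for large data and $f=0$, when $\lambda=\rho^\beta$ with $\beta\ge1$ \cite{VK,HL,FJLL,FHL,LLY}. For constant viscosities and large data the question is open. We show that the answer is negative for nearly isothermal gases once one admits a force that is negligible at small scales.

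\begin{defn}
We call $(\rho,u,f)$ an imploding solution with blow-up time $T$ if
\begin{itemize}
\item it is smooth on $(\mathbb{R}^2\times[0,T])\setminus\{(0,T)\}$ and solves (\ref{NS}) for $0\le t<T$;
\item $\inf\rho>0$, and $(\rho-\tilde\rho,u,f)$ vanishes outside a fixed ball;
\item $\rho(0,t)\to\infty$ as $t\to T$.
\end{itemize}
\end{defn}

Our assumptions on the pressure and the viscosities are
\begin{equation}\label{hyp}
\left\{\begin{array}{l}
P=A\rho^\gamma,\quad A>0,\quad\gamma\ge1,\\
\mu>0,\quad\lambda\in C^\infty((0,\infty)),\quad\mu+\lambda\ge0,\\
|\rho^i\lambda^{(i)}(\rho)|\le C\rho^\beta\quad\textrm{for }\rho\ge1,\ i=0,1,2,\qquad 0\le\beta<\frac12 .
\end{array}\right.
\end{equation}
The energy is
$$
\mathcal{E}(t)=\int\Big(\frac12\rho|u|^2+G(\rho)\Big)dx,\qquad
G(\rho)=\rho\int_{\tilde\rho}^\rho\frac{P(s)-P(\tilde\rho)}{s^2}ds .
$$

Our main result is the following.

\begin{thm}\label{main}
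Let $0\le\beta<\frac12$, and let $\kappa\in[1.99,2)$ satisfy $\kappa(1-\beta)>1$. There are $\gamma_0>1$ and $\nu\in(0,1)$, depending only on $\beta$ and $\kappa$, with the following property. Assume (\ref{hyp}) with $1\le\gamma<\gamma_0$. Then, for all $\tilde\rho>0$ and $\varepsilon>0$, the system (\ref{NS}) has an imploding solution such that
\begin{equation}\label{small}
\sup_{0\le t<T}\mathcal{E}(t)+\int_0^T\|f(\cdot,t)\|_{C^\nu}dt\le\varepsilon,
\end{equation}
\begin{equation}\label{force}
\|f(\cdot,t)\|_{C^\nu}\le C(T-t)^{-1+\nu},\qquad\sup_{0\le t<T}\|f(\cdot,t)\|_{L^{2+\nu}}<\infty,
\end{equation}
and, as $t\to T$,
\begin{equation}\label{rates}
\rho(0,t)=(T-t)^{-\kappa},\qquad\|u(\cdot,t)\|_{L^\infty}\asymp(T-t)^{-\kappa(\gamma-1)/2}.
\end{equation}
\end{thm}

\begin{rem}
The theorem covers all constant viscosities ($\beta=0$), including the isothermal gas. It also covers the Vaigant-Kazhikhov law $\lambda=c\rho^\beta$ for every $\beta<\frac12$. The ball containing the supports can be taken arbitrarily small, so the same result holds on the torus.
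\end{rem}

\begin{rem}
For constant viscosities, (\ref{NS}) is invariant under
$$
(\rho,u,f)\mapsto(l^{1/\gamma}\rho,\ l^{1-b_*}u,\ l^{2-b_*}f)(l^{b_*}x,lt),\qquad b_*=\frac{\gamma+1}{2\gamma}\le1 .
$$
Magnifying the singular point means letting $l\to0$. By (\ref{force}), the rescaled force then tends to zero locally in $L^1_tL^\infty_x$, at a power rate. In this sense it is subcritical. By (\ref{small}), the force gives no particle a total impulse larger than $\varepsilon$ per unit mass. Yet for $\gamma>1$ the velocity becomes unbounded. The rate $\kappa$ is far above the scale-invariant rate $1/\gamma$.
\end{rem}

\begin{rem}
Stopping the solution before $T$ gives one smooth initial datum and smooth forces, bounded in $L^1_tC^\nu_x\cap L^\infty_tL^{2+\nu}_x$, for which $\sup\rho$ is arbitrarily large. So no a priori bound for the density can depend on the force only through these norms. This does not conflict with \cite{ZF}, where the admissible energy depends on an upper bound for $\rho_0$ and derivatives of $f$ are controlled.
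\end{rem}

\begin{rem}
We do not obtain a force that is bounded near $(0,T)$, and we do not settle the case $f=0$. The number $\gamma_0$ is not explicit, and the range $\frac12\le\beta<1$ is not covered.
\end{rem}

We now describe the proof. We look for an almost inviscid collapse so fast that viscosity becomes negligible. For $\gamma=1$ this requires $\kappa>1$, whereas a radial self-similar flow crossing its sonic line smoothly has $\kappa<1$ (Remark \ref{radial}). An expansion shock would allow any $\kappa<2$, but it needs a supply of energy.

We take this energy from the swirl. The fluid is arranged in thin spiral layers which slide along one another. The differential rotation unwinds the spirals, makes them radial at one radius, and winds them up again. Near that radius the sliding produces a large radial stress, and the mean flow passes smoothly from a subsonic to a supersonic state, as in a nozzle.

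In Section \ref{S2} we construct an exact self-similar solution of the equations for infinitely thin layers. In Section \ref{S3} we replace it by a smooth flow whose number of layers grows like a small power of $(T-t)^{-1}$. The mass equation holds exactly. The error in the momentum equation, viscosity included, is smaller than the inertial terms by a power of $T-t$. Section \ref{S4} localizes this flow and proves Theorem \ref{main}.

Let us place the result among earlier works. Vaigant-Kazhikhov \cite{VK} proved global regularity for $\lambda=\rho^\beta$ with $\beta>3$, and Huang-Li \cite{HL} for $\beta>\frac43$. The case $\beta>1$ is due to Fan-Jiang-Li-L\"u \cite{FJLL}, and the case $\beta=1$ to Fan-Huang-Lei \cite{FHL} and Li-Liang-Ye \cite{LLY}. The blow-up theorems of Xin \cite{Xin} and Zhang-Fang \cite{ZF} rely on a compactly supported density. Vaigant \cite{Va} gave an example of blow-up driven by an unbounded force in a Lebesgue class.

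In three dimensions, unforced implosions were constructed by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS}; see also \cite{BCG,CGSS}. They come from radial Euler profiles that outrun viscosity. In two dimensions such profiles give singularities of the Euler equations, also with swirl \cite{CCSV}, but they are too slow for (\ref{NS}). To our knowledge, no singularity was known for (\ref{NS}) on the plane or the torus with the laws (\ref{hyp}), positive density and a subcritical force.

Several known ideas enter our proof. Blow-up under a force that is integrable in time with values in a H\"older space was obtained by C\'ordoba-Mart\'inez-Zoroa-Zheng \cite{CMZ} for the hypodissipative incompressible equations. The use of waves in a shear to supply the stress that a collapsing background lacks is central to OpenAI's construction for the 3-D incompressible equations \cite{OA,LR}, where the force is smooth. The unwinding of a shear wave is Orr's mechanism \cite{Orr}. The layered equations, and the coordinates used in Section \ref{S3}, are variants of those of Benney \cite{Be} and Zakharov \cite{Za}.

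\section{Self-similar layered flows}\label{S2}
Rescaling $x$ and $u$ multiplies the viscosities by a constant, so we may assume $A=1/\gamma$. Let $h'(\rho)=\rho^{\gamma-2}$. Fix $\kappa\in[1.99,2)$ and put
$$
b=1-\frac{\kappa(\gamma-1)}2,\qquad a=2b-1,\qquad g=b(1-b),\qquad\eta=2b-\kappa=2-\gamma\kappa .
$$
We always take $\gamma$ so close to $1$ that $a\ge0.99$ and $\eta\ge(2-\kappa)/2$. Note that $\eta\le0.01$. We use polar coordinates $(r,\theta)$ and write $\tau=T-t$, $\xi=r/\tau^b$.

\begin{defn}\label{layer}
A layered flow consists of functions $\phi(r,t)$ and $m_\alpha(r,t)>0$, $\alpha\in[0,1]$, with $\partial_rm_\alpha>0$. We associate with it
$$
n_\alpha=\partial_rm_\alpha,\qquad v_\alpha=-\frac{\partial_tm_\alpha}{\partial_rm_\alpha},\qquad\varrho=\frac{n_0+n_1}r,
$$
$$
D_\alpha=\partial_t+v_\alpha\partial_r,\qquad\omega_\alpha=D_\alpha\phi,\qquad\mathcal{T}_\alpha=D_\alpha(r^2\omega_\alpha),
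$$
and the residuals
$$
\mathcal{R}_\alpha=D_\alpha v_\alpha-r\omega_\alpha^2+\partial_rh(\varrho)+\phi_r\mathcal{T}_\alpha,\qquad
\mathcal{R}=\frac{n_0\mathcal{T}_0+n_1\mathcal{T}_1}{r^2\varrho}.
$$
\end{defn}

A particle of type $\alpha$ slides along a spiral $\theta=\phi(r,t)+\mathrm{const}$ with radial velocity $v_\alpha$. The torque that keeps it there is $\mathcal{T}_\alpha$, and $\mathcal{R}_\alpha=0$ is its equation of motion. Only the types $0$ and $1$ carry mass, and $\mathcal{R}=0$ says that the torques are internal. The other types will fill thin transition zones.

\begin{prop}\label{profile}
There are $\gamma_1>1$, $\Omega>0$ and $C_0$, depending only on $\kappa$, such that for $1\le\gamma<\gamma_1$ there is a smooth layered flow
\begin{equation}\label{ansatz}
m_\alpha=\eta^{-1}\tau^\eta j_\alpha(\xi),\qquad\phi=-\Omega\log\tau+\Phi(\xi),\qquad0<\xi<\infty,
\end{equation}
with $\mathcal{R}_\alpha=\mathcal{R}=0$ and the following properties.
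\begin{description}
\item[(1)] $|\partial_\alpha\log j_\alpha|\le C_0$.
\item[(2)] As $\xi\to0$, the functions $\log j_\alpha-\log(\eta\xi^2/4)$ and $\Phi+\frac{2\Omega}\eta\log\xi$ are $O(\xi^2)$, and so are all their derivatives with respect to $\partial_\alpha$ and $\xi\partial_\xi$.
\item[(3)] The functions $\log j_\alpha-\frac\eta b\log\xi$ and $\Phi+\frac\Omega b\log\xi$ are smooth functions of $(\alpha,\zeta)\in[0,1]^2$, where $\zeta=\xi^{-1/b}$.
\end{description}
\end{prop}

We first reduce the problem to an ODE. Set
$$
w_\alpha=\frac{\eta j_\alpha}{j_\alpha'},\qquad p=\xi\Phi',\qquad\Gamma_\alpha=\Omega\xi^2+\xi pw_\alpha,\qquad R=\frac1\xi\sum\frac{j_\alpha}{w_\alpha}.
$$
All sums in this section are over $\alpha=0,1$. We have $v_\alpha=\tau^{b-1}(w_\alpha-b\xi)$, $r^2\omega_\alpha=\tau^a\Gamma_\alpha$ and $\varrho=\tau^{-\kappa}R$. The equations $\mathcal{R}_\alpha=0$ and $\mathcal{R}=0$ become
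\begin{gather}
w_\alpha w_\alpha'=aw_\alpha+g\xi+\xi^{-3}\Gamma_\alpha^2-R^{\gamma-2}R'-\xi^{-1}p\,(w_\alpha\Gamma_\alpha'-a\Gamma_\alpha),\label{rad}\\
\sum j_\alpha(\Gamma_\alpha'-a\Gamma_\alpha/w_\alpha)=0.\label{tor}
\end{gather}
Inserting the definition of $\Gamma_\alpha$, we can also write (\ref{rad}) as
\begin{equation}\label{bern}
\Big(\frac{1+p^2}2w_\alpha^2\Big)'=a(1+p^2)w_\alpha+a\Omega\xi p+(g+\Omega^2)\xi-R^{\gamma-2}R'.
\end{equation}

For the two massive types we introduce
$$
j=j_0+j_1,\quad\vartheta=\frac{j_1}j,\quad w=(1-\vartheta)w_0+\vartheta w_1,\quad q=\frac{w_1-w_0}w,\quad z=pw,\quad y=1+\frac z{\Omega\xi}.
$$
Thus $w_0=w(1-\vartheta q)$, $w_1=w(1+(1-\vartheta)q)$ and $R=j\Theta/(\xi w)$, where
$$
\Theta=1+\frac{\vartheta(1-\vartheta)q^2}{(1-\vartheta q)(1+(1-\vartheta)q)}.
$$
Put $E=q(1+(\frac12-\vartheta)q)$ and $Q=(j/\xi)^{\gamma-1}$. The difference of the Bernoulli constants, and the radial momentum flux per unit mass flux, are
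\begin{equation}\label{alg}
B=\frac{1+p^2}2(w_1^2-w_0^2)=(w^2+z^2)E,\qquad k=w+\frac{\xi R^\gamma}{\gamma j}=w+\frac Q\gamma\Big(\frac\Theta w\Big)^\gamma .
\end{equation}
Since $\Gamma_\alpha=\Omega\xi^2(1+(y-1)w_\alpha/w)$, we have $\sum j_\alpha\Gamma_\alpha=\Omega\xi^2jy$ and
$$
\sum\frac{j_\alpha\Gamma_\alpha}{w_\alpha}=\frac{\Omega\xi^2j}w(\Theta-1+y),\qquad
\sum\frac{j_\alpha\Gamma_\alpha^2}{w_\alpha}=\frac{\Omega^2\xi^4j}w(\Theta-1+y^2).
$$
Take the difference of the two equations (\ref{bern}), then (\ref{tor}), then the sum of the two equations (\ref{rad}) with weights $j_\alpha/w_\alpha$. Together with $j_\alpha'=\eta j_\alpha/w_\alpha$ this gives the equivalent system
\begin{equation}\label{ode}
\left\{\begin{aligned}
j'&=\frac{\eta\Theta j}w,\qquad\vartheta'=-\frac{\eta\vartheta(1-\vartheta)qw}{w_0w_1},\qquad B'=\frac{2aB}{w_0+w_1},\\
y'&=\frac{ay+(\Theta-1)(a+\eta-\eta y)}w-\frac{2y}\xi,\\
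k'&=a+\eta+\frac\Theta w(g\xi-\eta k)+\frac{k-w}\xi+\frac{\Omega^2\xi}w(\Theta-1+y^2).
\end{aligned}\right.
\end{equation}

Fix a small absolute constant $q_0\le0.01$. We call a state \emph{regular} if
$$
0\le q\le q_0,\qquad|\vartheta-\tfrac12|\le\tfrac14,\qquad w^2/R^{\gamma-1}\notin(\tfrac12,2).
$$
At such a state $\Theta\le1.01$ and $0.99q\le E\le1.01q$. If we eliminate $q$ by the first relation in (\ref{alg}), then $\partial k/\partial w=1-R^{\gamma-1}w^{-2}(1+O(q^2))\ne0$. So near a regular state (\ref{alg}) determines $(w,q)$ smoothly, and (\ref{ode}) is a smooth ODE.

\begin{rem}\label{radial}
If $q=0$, the flow is radial with swirl. For $\gamma=1$ the last equation in (\ref{ode}) is then
$$
(1-w^2)w'=2-\kappa-w^2-w/\xi-\Omega^2\xi y^2w .
$$
A smooth passage through $w=1$ forces $\kappa<1$.
\end{rem}

We will use the strong unstable manifold theorem in the following form (see \cite{Fe}). Consider a smooth vector field and an equilibrium, both depending smoothly on parameters. Suppose that a group of eigenvalues has real parts at least some $c>0$ and that the others have real parts at most $0$. Then the orbits tending exponentially to the equilibrium in backward time form a smooth local manifold. It is tangent to the spectral subspace of that group and depends smoothly on the parameters.

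Write $\hat w=w/\xi$ and $\hat B=B/\xi^2$. We begin at the center.

\begin{lem}\label{center}
There is $\xi_0\in(0,1)$ with the following property. For $\gamma$ near $1$, $\Omega\in[0,1]$ and all sufficiently small positive values of $y(\xi_0)$ and $\hat B(\xi_0)$, (\ref{ode}) has a regular solution on $(0,\xi_0]$ which depends continuously on these parameters. It satisfies $\eta/4\le\hat w\le\eta$, $|\vartheta(\xi_0)-\frac12|\le C\hat B(\xi_0)$, and
\begin{equation}\label{origin}
(R,\hat w,\vartheta,q,y)=(1,\tfrac\eta2,\tfrac12,0,0)+O(\xi^2).
\end{equation}
All $\xi\partial_\xi$-derivatives of the remainder are also $O(\xi^2)$. The constants are uniform in the parameters.
\end{lem}
\begin{proof}
Put $J=j/\xi^2$ and $K=jk/\xi$. The relations
$$
K=R^\gamma/\gamma+\xi^2J\hat w,\qquad R\hat w=J\Theta,\qquad\hat B=(\hat w^2+\Omega^2(y-1)^2)E
$$
determine $(R,\hat w,q)$ near $(1,\eta/2,0)$ as smooth functions of $(\xi^2,y,\hat B,\vartheta,K,J)$. In the variable $\log\xi$, these six quantities solve a smooth autonomous system. In particular,
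$$
\xi J'=\eta R-2J,\qquad\xi K'=\xi^2\big[(a+\eta-\hat w)J+gR+\Omega^2J(\Theta-1+y^2)/\hat w\big].
$$
The point $(0,0,0,\frac12,1/\gamma,\eta/2)$ is an equilibrium. The linearization there is triangular, with diagonal $2,\ 2a/\eta-2,\ 2a/\eta-2,\ 0,\ 0,\ -2$. Hence its strong unstable manifold is a graph over $(\xi^2,y,\hat B)$. We take the orbits on this manifold.

The equations for $(y,\hat B)$ vanish at $y=\hat B=0$, and $2a/\eta-2>3$. So near the equilibrium both $\hat B$ and $|(y,\hat B)|$ grow at least like $\xi^3$. This gives (\ref{origin}). Since $\xi\vartheta'=O(\hat B)$, it also gives the bound on $\vartheta(\xi_0)$. The bounds on derivatives follow by differentiating the system.
\end{proof}

Next we follow the solution until the spirals begin to unwind. Let $s$ be a large parameter, and choose
\begin{equation}\label{seed}
\Omega=s^{-3/4},\qquad y(\xi_0)=e^{-s},\qquad\hat B(\xi_0)=Is^{-2}e^{-s}.
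\end{equation}
Here $I>0$ is a shooting parameter. Put $\eta_*=2-\kappa$ and $k_*=\eta_*^{1/2}+\eta_*^{-1/2}$.

\begin{lem}\label{sub}
Let $\gamma=1$. There is $c_1>0$, depending only on $\kappa$, with the following property. Let $0<I_-<I_+$, let $L\ge1$ be large in terms of $I_+$, and let $s$ be large. For $I\in[I_-,I_+]$ the solution stays regular up to the first point $\xi_1$ where $y\ge\frac12$ and $z=-L$. At $\xi_1$ we have $z'>0$, $w<\frac12$ and $c_1s\le\xi_1\le s$. Moreover, as $s\to\infty$, uniformly in $I$,
$$
k(\xi_1)\to k_*,\qquad\vartheta(\xi_1)\to\tfrac12,\qquad B(\xi_1)=I(\xi_1/s)^2(1+o(1)).
$$
\end{lem}
\begin{proof}
We work before $\xi_1$, on an interval where the state is regular and
$$
w\le\tfrac12,\qquad\xi\le s,\qquad0<y<1,\qquad\hat B/y\le2Is^{-2}.
$$
We will improve all these bounds. Now $a=1$, $g=0$, $\eta=\eta_*$ and $\Theta/w=k-w$. Therefore
\begin{equation}\label{k1}
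k'=1+\eta-(k-w)(\eta k-1/\xi)+\mathcal{C},\qquad0\le\mathcal{C}\le2s^{-1/2}k .
\end{equation}
The right side is positive when $k=\eta^{-1/2}$ and when $k=1/(\eta\xi)$. It is negative when $k$ exceeds a constant depending only on $\kappa$. Since $k(\xi_0)>1/(\eta\xi_0)$, we get $\max\{\eta^{-1/2},1/(\eta\xi)\}\le k\le C$. It follows that
$$
c\le w\le1.07\min\{\eta^{1/2},\eta\xi\},\qquad y'\ge y(1/w-2/\xi)\ge8y .
$$
In particular $y$ increases and $\xi\le\xi_0+s/8$.

By (\ref{alg}),
\begin{equation}\label{E1}
E\le\frac B{z^2}\le\frac{2Is^{-1/2}y}{(1-y)^2}.
\end{equation}
While $y\le\frac12$, this gives $E\le8Is^{-1/2}y$. Then $y'\le Cy$ for large $s$, with $C$ depending only on $\kappa$. So $y$ reaches $\frac12$ only when $\xi\ge c_1s$, and at that point $z\le-c_1s^{1/4}/2<-L$.

From there until $\xi_1$, we have $z'=\Omega(\xi y'+y-1)>0$ and $1-y\ge Ls^{-1/4}$. Hence $E\le2I/L^2$, which is less than $q_0/2$ for large $L$. On the whole interval,
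\begin{equation}\label{E2}
\int E\,d\xi\le\int\frac{E\,dy}{8y}\le Is^{-1/4}.
\end{equation}
By (\ref{ode}), $\vartheta'=O(E)$ and $(\log(\hat B/y))'=O(E+E^2/y)=O(E)$. Thus $\vartheta=\frac12+o(1)$ and $\hat B/y=Is^{-2}(1+o(1))$. All the assumed bounds are improved, so $\xi_1$ is reached. The formula for $B(\xi_1)$ follows because $y(\xi_1)\to1$.

Finally, let $w_-(k)$ be the smaller root of $w+1/w=k$. Then $w=w_-(k)+O(E^2)$, and (\ref{k1}) gives
$$
k'=1+\eta-\eta k/w_-(k)+O(\xi^{-1}+E+s^{-1/2}).
$$
The main term vanishes at $k_*$, and its derivative in $k$ is at most $-\eta$. Integrating over $[\xi_1/2,\xi_1]$ and using (\ref{E2}), we obtain $k(\xi_1)\to k_*$.
\end{proof}

The main step is the passage to the supersonic regime. Define
$$
B_*=\max\Big\{2w^2\Big(1-\frac1{w(k_*-w)}\Big)^{1/2}:\ \eta_*^{1/2}\le w\le\eta_*^{-1/2}\Big\},
$$
and take $I_-=B_*/4$ and $I_+=4B_*/c_1^2$.

\begin{lem}\label{sonic}
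Let $L$ be large, then $s$ large, then $\gamma-1\ge0$ small. There is $I\in[I_-,I_+]$ for which the solution continues smoothly, with $w_1>w_0>0$, to a point $\xi_2\in[c_1s,2s]$ where
\begin{equation}\label{exit}
z=L,\qquad w>k_*/2,\qquad B\le3B_*,
\end{equation}
and where $(k,\vartheta,Q)$ is as close to $(k_*,\frac12,1)$ as we wish. On $[\xi_1,\xi_2]$, the quantities $1/w$ and $w_1/w_0$ are bounded independently of $\gamma$.
\end{lem}
\begin{proof}
For fixed $s$, continuous dependence extends Lemma \ref{sub} to $\gamma$ near $1$, with arbitrarily small changes in $\xi_1$ and in the state there. In particular $Q(\xi_1)$ is near $1$. The state at $\xi_1$ is continuous in $I$. So on some subinterval of $[I_-,I_+]$, the value $B(\xi_1)$ runs from $B_*/2$ to $2B_*$ and stays between these numbers. We restrict $I$ to this subinterval.

Let $\Lambda=(k,B,\vartheta,Q,\xi/s)$, and regard $\mathbf{e}=(\gamma-1,s^{-1/4},gs^{3/4})$ as three independent small parameters. The value $\Lambda(\xi_1)$ is as close as we wish to the compact set
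$$
\mathcal{K}=\{k_*\}\times[B_*/2,2B_*]\times\{\tfrac12\}\times\{1\}\times[c_1,1].
$$

\emph{The constraint.} The second relation in (\ref{alg}) gives $\Theta=w(\gamma(k-w)/Q)^{1/\gamma}$. Where $\Theta>1$, this determines $q\in(0,1/\vartheta)$ smoothly. The first relation then reads
$$
z^2=\Psi(w,\Lambda):=B/E-w^2 .
$$
For $\Lambda\in\mathcal{K}$ and $\gamma=1$ we have $\Theta=w(k_*-w)$ and $E=2(1-1/\Theta)^{1/2}$, on the interval $\eta_*^{1/2}<w<\eta_*^{-1/2}$. So $\Psi\to\infty$ at both ends, and
$$
\frac{\partial_w\Psi}w=\frac{B(2-k_*/w)}{4\Theta^{1/2}(\Theta-1)^{3/2}}-2 .
$$
This is negative for $w\le k_*/2$. For $w>k_*/2$ it has a positive derivative and tends to infinity. Hence $\Psi$ has exactly one critical point $w_c>k_*/2$, a nondegenerate minimum. The minimum value $M$ has the sign of $B-B_*$.

Take $L^2\ge2\max_{\mathcal{K}}|M|$. For $\Lambda$ near $\mathcal{K}$ and $\gamma$ near $1$, the function
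$$
X=\mathrm{sgn}(w-w_c(\Lambda))\,(\Psi-M(\Lambda))^{1/2}
$$
is a smooth coordinate replacing $w$ on any fixed compact subinterval. We choose one that covers $|X|\le2L$. It may be taken to contain $w(\xi_1)$, since $E(\xi_1)=B/(w^2+L^2)$ is bounded below. The constraint is now
\begin{equation}\label{morse}
z^2=X^2+M(\Lambda).
\end{equation}

\emph{The equations.} We have $y=1+s^{-1/4}z/(\xi/s)$ and $z'=\Omega\xi y'+z/\xi$. By (\ref{ode}), both $s^{-1/4}z'$ and $s^{-1/4}\Lambda'$ are smooth functions of $(z,X,\Lambda,\mathbf{e})$. At $\mathbf{e}=0$ the first equals $(\xi/s)\Theta/w>0$ and the second vanishes. So (\ref{ode}) takes the form
$$
d\Lambda/dz=\mathcal{G}(z,X,\Lambda,\mathbf{e}),\qquad\mathcal{G}\textrm{ smooth},\qquad\mathcal{G}|_{\mathbf{e}=0}=0 .
$$
Consider the vector field
\begin{equation}\label{vf}
\dot z=X,\qquad\dot X=z-\tfrac12\nabla_\Lambda M\cdot\mathcal{G},\qquad\dot\Lambda=X\mathcal{G}.
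\end{equation}
It conserves $z^2-X^2-M(\Lambda)$. For small $\mathbf{e}$ it has a manifold of equilibria $X=0$, $z=z_0(\Lambda,\mathbf{e})$. At each of them one eigenvalue is near $1$, one is near $-1$, and the others vanish.

At $\mathbf{e}=0$ the strong unstable curves are the lines $X=z$, $\Lambda=\mathrm{const}$. So for small $\mathbf{e}$ they are smooth graphs over $z\in[-L,L]$, close to these lines. The map that sends $\Lambda$ at the equilibrium to $\Lambda$ at $z=-L$ is $C^1$-close to the identity. Thus for each $\Lambda$ near $\mathcal{K}$ one such curve passes through a point $(-L,X^-(\Lambda),\Lambda)$. The function $X^-$ is continuous, and $X^-\to-L$ uniformly as $\mathbf{e}\to0$.

\emph{Shooting.} At $\xi_1$ we have $z=-L$ and $X=-(L^2-M)^{1/2}$, because $w<\frac12<w_c$. At the two ends of the interval of $I$, the values of $M$ have opposite signs and are bounded away from $0$. Hence $X-X^-(\Lambda)$ changes sign. For some $I$, the state at $\xi_1$ therefore lies on an unstable curve.

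Along this curve (\ref{morse}) holds. Also $d\Lambda/dz=\mathcal{G}$ where $X\ne0$, and hence everywhere by continuity. Since $d\xi/dz>0$, the curve defines a smooth solution of (\ref{alg})--(\ref{ode}). It continues the earlier solution smoothly, because the state at $\xi_1$ is regular. At $z=L$ we have $X>0$, so $w>w_c>k_*/2$. The other claims hold because $\Lambda$ changes arbitrarily little and $w$ stays in a fixed compact interval.
\end{proof}

It remains to reach $\xi=\infty$.

\begin{lem}\label{super}
Let $L$ be large, then $s$ large, then $\gamma-1\ge0$ small. The solution of Lemma \ref{sonic} is regular on $[\xi_2,\infty)$, and $\int_{\xi_2}^\infty E\,d\xi/w\le1$. The functions $\vartheta$, $(\hat w-b)/\zeta$, $q/\zeta$ and $y/\zeta$ are smooth in $\zeta=\xi^{-1/b}$ up to $\zeta=0$.
\end{lem}
\begin{proof}
Let $\mathsf{t}=\int_{\xi_2}^\xi d\xi/w$. We work on an interval where the state is regular, $w\ge4$ and $R^{\gamma-1}\le2$. By (\ref{exit}) these conditions hold strictly at $\xi_2$. On this interval $w\le k\le1.13w$, and
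\begin{equation}\label{k2}
k'\ge a+\eta-\eta\Theta k/w\ge0.98 .
\end{equation}
Hence $k\ge k(\xi_2)e^{0.8\mathsf{t}}\ge9e^{0.8\mathsf{t}}$ and $w>7e^{0.8\mathsf{t}}$. Also $j\le j(\xi_2)e^{0.02\mathsf{t}}$, so $R\le1.2R(\xi_2)$ and $R^{\gamma-1}<2$. Moreover,
$$
B\le3B_*e^{1.1\mathsf{t}},\qquad E\le B/w^2\le B_*e^{-\mathsf{t}/2},\qquad0\le y\le3e^{\mathsf{t}} .
$$

Fix $\mathsf{t}_1$ with $B_*e^{-\mathsf{t}_1/2}\le q_0/10$. By (\ref{ode}),
$$
\frac d{d\mathsf{t}}\frac k\xi\le3\frac k\xi+2g+\Omega^2(1+y^2).
$$
So $w/\xi\le\frac14$ for $\mathsf{t}\le\mathsf{t}_1$, provided that $s$ is large and $\gamma$ is near $1$. Then $y$ increases on this interval. Hence $z\ge L$ and $E\le3B_*e^{1.1\mathsf{t}_1}/L^2$ there.

For large $L$ we conclude that $E\le q_0/10$ and $\int E\,d\mathsf{t}\le q_0$ throughout. Since $|d\vartheta/d\mathsf{t}|\le E$, the state remains strictly regular. The bounds above and (\ref{ode}) also keep all unknowns bounded on bounded intervals of $\xi$. The solution is therefore global.

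By (\ref{k2}), $\hat w\ge0.9$ for large $\xi$. Then (\ref{ode}) shows in turn that $\hat B$, $q$ and $y$ are $O(\xi^{-1/2})$. For $\hat k=k/\xi=\hat w+O(\xi^{-2})$ it gives
$$
\xi\hat k'=-(\hat k-b)\Big(1+\frac{1-b}{\hat k}\Big)+O(\xi^{-1/2}).
$$
Thus $\hat k-b=O(\xi^{-1/2})$.

Put $V=(j/\xi^2)^{(\gamma-1)/2}/\xi$, so that $\hat k=\hat w+\gamma^{-1}V^2(\Theta/\hat w)^\gamma$ and $V=O(\xi^{-1})$. Let $Y=(\hat k-b,y,\hat B,V)$. Near $Y=0$, the pair $(Y,\vartheta)$ solves a smooth autonomous system in $\log\xi$. We have
$$
\frac ab-2=-1-\frac{1-b}b=\frac{\gamma-1}2\Big(\frac\eta b-2\Big)-1=-\frac1b ,
$$
so this system has the form
$$
\xi Y'=-Y/b+O(|Y|^2),\qquad\xi\vartheta'=O(|Y|).
$$
Since $\int^\infty|Y|\,d\xi/\xi<\infty$, the function $Y/\zeta$ is bounded. The pair $(Y/\zeta,\vartheta)$ solves an ODE in $\zeta$ whose right side is smooth at $\zeta=0$. It therefore extends smoothly to $\zeta=0$, and the lemma follows.
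\end{proof}

\noindent\textbf{Proof of Proposition \ref{profile}.}

Fix $L$, $s$ and $\gamma_1$ as in Lemmas \ref{center}--\ref{super}. We obtain $w_0<w_1$, $j_0$, $j_1$ and $p$ on $(0,\infty)$, satisfying (\ref{rad}) for $\alpha=0,1$ and (\ref{tor}). Uniformly in $\gamma\in[1,\gamma_1)$,
\begin{equation}\label{lag}
\frac{w_1}{w_0}\le C,\qquad\int_0^\infty\frac qw\,d\xi\le C .
\end{equation}
For the other types, put $w^\sigma=((1-\sigma)w_0^2+\sigma w_1^2)^{1/2}$. Let $\sigma_\alpha$ solve
$$
\sigma'=2a\sigma\Big(\frac1{w^\sigma+w_0}-\frac1{w_1+w_0}\Big),\qquad\sigma_\alpha(1)=\alpha .
$$
The constants $0$ and $1$ are solutions, so $\sigma_\alpha\in[0,1]$. Set $w_\alpha=w^{\sigma_\alpha}$. Then $\frac12(1+p^2)(w_\alpha^2-w_0^2)=\sigma_\alpha B$, and its derivative is $a(1+p^2)(w_\alpha-w_0)$. Hence (\ref{bern}) holds for all $\alpha$. Define
$$
j_\alpha(\xi)=\frac{\eta\xi^2}4\exp\int_0^\xi\Big(\frac\eta{w_\alpha}-\frac2{\xi'}\Big)d\xi'.
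$$
By (\ref{origin}) this agrees with the given $j_0$ and $j_1$.

The right side of the equation for $\sigma$, and its $\sigma$-derivatives, are $O(q/w)$. So (\ref{lag}) gives $|\partial_\alpha\sigma_\alpha|\le C$, then $|\partial_\alpha w_\alpha^{-1}|\le Cq/w$, and then (1). Recall that $\xi\Phi'=\Omega(y-1)/\hat w$. With a suitable additive constant in $\Phi$, (2) follows from (\ref{origin}). Finally, $q/\zeta$ is smooth at $\zeta=0$, so $\sigma_\alpha$ solves a smooth ODE in $\zeta$. Thus (3) follows from Lemma \ref{super}.
{\hfill$\square$\medskip}

\section{Construction of the flow near the singular point}\label{S3}
We now replace the layered flow by a smooth one. Let
$$
\ell=\tau+r^{1/b}
$$
be the local time scale. The natural size of the acceleration is $\ell^{b-2}$.

\begin{prop}\label{inner}
Let $\beta$ and $\kappa$ be as in Theorem \ref{main}. There is $\delta\in(0,\frac1{13})$, depending only on $\beta$ and $\kappa$, with the following property. For each $\gamma\in[1,\gamma_1)$, (\ref{NS}) has a smooth solution in a region $\{\tau>0,\ \ell\le\ell_0\}$ such that
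\begin{gather}
\rho\asymp\ell^{-\kappa},\qquad\rho\ge1,\qquad|u|\le C\ell^{b-1},\label{in1}\\
|f|\le C\ell^{b-2+\delta},\qquad|\nabla f|\le C\ell^{-2-12\delta}.\label{in2}
\end{gather}
It satisfies (\ref{rates}). All derivatives of $(\rho,u,f)$ are bounded where $r$ is bounded below.
\end{prop}

The proof takes the rest of this section. Write $S_\alpha=-\eta^{-1}\log m_\alpha$. By Proposition \ref{profile} (1),
\begin{equation}\label{C1}
|\partial_\alpha S_\alpha|\le C_1:=\frac{2C_0}{2-\kappa}.
\end{equation}
Choose $\varphi,\tilde\varphi\in C_c^\infty(\mathbb{R};[0,1])$ such that
\begin{itemize}
\item $\sum_{i\in\mathbb{Z}}\varphi(\cdot-i)=1$ and $\mathrm{supp}\,\varphi\subset[-0.6,0.6]$;
\item $\tilde\varphi=1$ on $[-0.7,0.7]$ and $\mathrm{supp}\,\tilde\varphi\subset[-0.8,0.8]$.
\end{itemize}
Fix $L_0\ge2C_1\|\tilde\varphi'\|_{L^\infty}$ so large that $\delta=(\log5)/(2L_0)$ satisfies
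\begin{equation}\label{delta}
\delta\le\frac{2-\kappa}4\le\frac\eta2,\qquad27\delta\le\kappa(1-\beta)-1 .
\end{equation}
This choice does not depend on $\gamma$. From now on constants may depend on $\gamma$, and $\ell_0$ is small.

First we modify the layered flow near $r=0$. Let
$$
S^\circ=-\frac1\eta\log\frac{\tau^{-\kappa}r^2}4,\qquad\phi^\circ=\Omega\Big(S^\circ-\frac{\log4}\eta\Big).
$$
Let $0\le\chi\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Replace $S_\alpha$ and $\phi$ by
$$
S^\circ+\chi(\xi/\tau^\delta)(S_\alpha-S^\circ),\qquad\phi^\circ+\chi(\xi/\tau^\delta)(\phi-\phi^\circ).
$$
The notation of Definition \ref{layer} now refers to the modified flow, with $m_\alpha=e^{-\eta S_\alpha}$. The bound (\ref{C1}) still holds. In the core $\xi\le\tau^\delta$ we have
\begin{equation}\label{core}
\varrho=\tau^{-\kappa},\qquad v_\alpha=-\frac{\kappa r}{2\tau},\qquad\omega_\alpha=\mathcal{T}_\alpha=0 .
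\end{equation}

All estimates are made in $\mathcal{O}=\{\ell\le\ell_0,\ \xi\ge\tau^\delta/2\}$, where $c\ell^{b+\delta}\le r\le\ell^b$. Let $Z$ denote either $\ell\partial_t$ or $r\partial_r$. Let $\mathcal{S}$ be the class of functions that are bounded on $\mathcal{O}$ together with all their derivatives with respect to $Z$ and $\partial_\alpha$. We write $F\in H\mathcal{S}$ if $F/H\in\mathcal{S}$.

\begin{lem}\label{symb}
In $\mathcal{O}$ we have $-r\partial_rS_\alpha\ge c$, $m_\alpha\asymp r^2\ell^{-\kappa}$ and $\varrho\asymp\ell^{-\kappa}$. Moreover,
\begin{gather*}
ZS_\alpha,\ \partial_\alpha S_\alpha,\ Z\phi\in\mathcal{S},\qquad\varrho\in\ell^{-\kappa}\mathcal{S},\qquad v_\alpha\in r\ell^{-1}\mathcal{S},\\
\omega_\alpha\in\ell^{-1}\mathcal{S},\qquad\mathcal{T}_\alpha\in r^2\ell^{-2}\mathcal{S},\qquad\mathcal{R}_\alpha,\ \mathcal{R}\in\ell^{b-2+\delta}\mathcal{S}.
\end{gather*}
\end{lem}
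\begin{proof}
For $\xi\le1$ we have $\ell\asymp\tau$. There $S_\alpha-S^\circ$ and $\phi-\phi^\circ$ lie in $\xi^2\mathcal{S}$, by Proposition \ref{profile} (2). For $\xi\ge1$ we have $\ell\asymp r^{1/b}$. There $S_\alpha+\frac1b\log r$ and $\phi+\frac\Omega b\log r$ are smooth functions of $\alpha$ and $\zeta=\tau r^{-1/b}\in[0,1]$, by Proposition \ref{profile} (3). Together with $j_\alpha'>0$ and Definition \ref{layer}, this gives all the claims except the last.

The residuals vanish for $\xi\ge2\tau^\delta$. For $\xi\le2\tau^\delta$ we have $\tau^\kappa\varrho-1\in\xi^2\mathcal{S}$ and $\tau^{-\kappa(\gamma-1)}=\tau^{2b-2}$, so $\partial_rh(\varrho)\in r\ell^{-2}\mathcal{S}$. Every other term of the residuals also lies in $r\ell^{-2}\mathcal{S}$. In this part of $\mathcal{O}$ we have $r\asymp\ell^{b+\delta}$, and the last claim follows.
\end{proof}

Next we distribute the types among the layers. The layers are labelled by $\psi\in\mathbb{R}/2\pi\mathbb{Z}$, and the particles within a layer by a number $\Sigma$. We write $\langle\cdot\rangle$ for the mean in $\psi$.

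Choose smooth periodic functions $U_0,U_1,U_2\ge0$ with disjoint supports, each positive on an arc of length $\pi/2$. Normalize them so that $\langle U_0(5\psi)U_2(\psi)\rangle=\langle U_1(5\psi)U_2(\psi)\rangle=1$. Choose smooth functions $\tilde U_0,\tilde U_1,\tilde U_2$ with values in $[0,1]$ and disjoint supports, each equal to $1$ near the support of the corresponding $U$. Define
\begin{align*}
W_\alpha(\Sigma,\psi)&=\sum_{i\ge0}\varphi(\Sigma/L_0-i)\,U_\alpha(5^{i+1}\psi)\,U_2(5^i\psi),\qquad\alpha=0,1,\\
\mathcal{A}(\Sigma,\psi)&=\sum_{i\ge0}\tilde\varphi(\Sigma/L_0-i)\,\tilde U_1(5^{i+1}\psi)\,\tilde U_2(5^i\psi),\\
W&=(1-e^{-2\delta\Sigma})(W_0+W_1)+2e^{-2\delta\Sigma}.
\end{align*}
Here $\mathcal{A}$ is the type of a particle and $W$ is its weight.

\begin{lem}\label{weights}
We have $0\le\mathcal{A}\le1$ and $|\partial_\Sigma\mathcal{A}|\le1/(2C_1)$. For $\alpha=0,1$, $\mathcal{A}=\alpha$ near $\mathrm{supp}\,W_\alpha$. For $\Sigma\ge0$, $\langle W_0\rangle=\langle W_1\rangle=1$ and $\langle W\rangle=2$.
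\end{lem}
\begin{proof}
For each $\Sigma$ at most two consecutive indices occur. Terms with consecutive indices $i$ and $i+1$ have disjoint supports, because one contains $U_\alpha$ or $\tilde U_1$ and the other $U_2$ or $\tilde U_2$, evaluated at the same point $5^{i+1}\psi$. Near the support of the $i$th term of $W_\alpha$, the $i$th term of $\mathcal{A}$ equals $\alpha$. The means follow from the normalization.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{inner}.}

\emph{Step 1: definition of the flow.} By (\ref{C1}) and Lemma \ref{weights}, the equation
$$
\Sigma=S_{\mathcal{A}(\Sigma,\psi)}(r,t)
$$
is a contraction. It has a unique smooth solution $\Sigma(r,t,\psi)$, with $|\Sigma-S_0|\le C_1$. In particular $\Sigma\ge0$ for small $\ell_0$. Write $v$, $\omega$, $\mathcal{T}$ for $v_\alpha$, $\omega_\alpha$, $\mathcal{T}_\alpha$ evaluated at $\alpha=\mathcal{A}(\Sigma,\psi)$. Derivatives in $r$ and $t$ are taken at fixed $\psi$, and $D=\partial_t+v\partial_r$. Since $D_\alpha S_\alpha=0$, we get $D\Sigma=0$. So the type is constant along $D$, and
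$$
n=W(\Sigma,\psi)\,\partial_re^{-\eta\Sigma}>0\qquad\textrm{satisfies}\qquad n_t+(nv)_r=0 .
$$

Let $\partial_\psi^{-1}$ denote the primitive with mean zero. Define
\begin{gather*}
\bar{\mathcal{T}}=\frac{\langle n\mathcal{T}\rangle}{\langle n\rangle},\qquad
\Pi=\varrho^{1-\gamma}\partial_\psi^{-1}\Big(\frac n{\langle n\rangle}(\mathcal{T}-\bar{\mathcal{T}})\Big),\qquad
\rho=\frac{\langle n(1+\Pi)\rangle}{r(1+\Pi)},\\
\theta=\phi+\psi+\Upsilon,\qquad\Upsilon=\partial_\psi^{-1}\Big(\frac{n(1+\Pi)}{\langle n(1+\Pi)\rangle}-1\Big).
\end{gather*}
The correction $\Pi$ creates the pressure differences that exert the torques. We will see that it is small. So $\psi\mapsto\theta$ is a diffeomorphism of the circle, and $(r,\psi)$ are coordinates for $r>0$. Let $u$ be the velocity field with polar components $(v,rD\theta)$. Then $D$ is its material derivative. Since $r\rho\theta_\psi=n$, the mass equation holds exactly. We define $f$ by the momentum equation.

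In the core, $\Sigma=S^\circ$, $\langle n\rangle=r\tau^{-\kappa}$ and $\Pi=0$. Also $\theta$ is a function of $(\Sigma,\psi)$, so $D\theta=0$. By (\ref{core}),
\begin{equation}\label{core2}
\rho=\tau^{-\kappa},\qquad u=-\frac{\kappa x}{2\tau},\qquad f=-\frac\kappa2\Big(1-\frac\kappa2\Big)\frac x{\tau^2}\qquad\textrm{for }|x|\le\tau^{b+\delta}.
\end{equation}
Thus the flow is smooth at $x=0$, and (\ref{in1})--(\ref{in2}) hold in the core.

\emph{Step 2: size of the corrections.} The local number of layers is of order $N=e^{2\delta S_0}=m_0^{-2\delta/\eta}$. By Lemma \ref{symb} and (\ref{delta}),
\begin{equation}\label{N}
c\ell^{-2\delta}\le N\le C\ell^{-4\delta}\qquad\textrm{in }\mathcal{O}.
\end{equation}
Near a given $(r,t)$, only indices $i$ with $5^i\asymp N$ occur in $W$ and $\mathcal{A}$. So $\Sigma$, $n$, $v$, $\omega$ and $\mathcal{T}$ have a common period in $\psi$ of size at most $C/N$. Let $\mathcal{S}_N$ be the class of functions with this period and with $|Z^i\partial_\psi^lF|\le C_{il}N^l$ for all $i,l$. The operator $\partial_\psi^{-1}$ maps functions of mean zero in $\mathcal{S}_N$ into $N^{-1}\mathcal{S}_N$.

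Implicit differentiation and Lemma \ref{symb} give
$$
\Sigma-S_0,\ \mathcal{A}(\Sigma,\psi)\in\mathcal{S}_N,\qquad n\in r\varrho\,\mathcal{S}_N,\qquad n\ge cN^{-1}r\varrho .
$$
Let $\alpha\in\{0,1\}$. If either $(\Sigma,\psi)$ or $(S_\alpha,\psi)$ lies in $\mathrm{supp}\,W_\alpha$, then $\Sigma=S_\alpha$ nearby, by Lemma \ref{weights} and uniqueness. Hence
\begin{align*}
n-\sum_{\alpha=0,1}W_\alpha(S_\alpha,\psi)n_\alpha&\in r\varrho N^{-1}\mathcal{S}_N,\\
n\mathcal{T}-\sum_{\alpha=0,1}W_\alpha(S_\alpha,\psi)n_\alpha\mathcal{T}_\alpha&\in r^3\ell^{-2}\varrho N^{-1}\mathcal{S}_N .
\end{align*}
Taking means, and using the bound on $\mathcal{R}$ and (\ref{N}), we find
\begin{equation}\label{mean}
\frac{\langle n\rangle}{r\varrho}-1\in N^{-1}\mathcal{S},\qquad\bar{\mathcal{T}}\in r^2\ell^{-2}\mathcal{S}\cap r\ell^{b-2+\delta}\mathcal{S}.
\end{equation}
Since $\varrho^{1-\gamma}r^2\ell^{-2}\asymp r^2\ell^{-2b}\le1$, it follows that
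\begin{equation}\label{corr}
\Pi,\ \Upsilon,\ \frac\rho\varrho-1\in N^{-1}\mathcal{S}_N,\qquad\theta_\psi\ge\frac cN,\qquad D\theta-\omega\in\ell^{-1}N^{-1}\mathcal{S}_N .
\end{equation}
This proves (\ref{in1}) for small $\ell_0$.

\emph{Step 3: the inviscid terms.} Let $f^E=Du+\nabla h(\rho)$, and let $\partial_\theta=\theta_\psi^{-1}\partial_\psi$. The polar components of $f^E$ satisfy
\begin{align*}
rf^E_\theta&=D(r^2D\theta)+\partial_\theta h(\rho),\\
f^E_r&=Dv-r(D\theta)^2+\partial_rh(\rho)-\theta_r\,\partial_\theta h(\rho).
\end{align*}
By the definitions of $\Pi$, $\rho$ and $\Upsilon$,
$$
\partial_\theta h(\rho)=-\Big(\frac\rho\varrho\Big)^{\gamma-1}\frac{\langle n(1+\Pi)\rangle}{\langle n\rangle(1+\Pi)^2}\,(\mathcal{T}-\bar{\mathcal{T}}).
$$
The factor $n$ has cancelled, so this formula is uniform even in the thin transition zones. By (\ref{mean}) and (\ref{corr}),
$$
\partial_\theta h(\rho)+\mathcal{T}\in r\ell^{b-2+\delta}\mathcal{S}_N,\qquad
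D(r^2D\theta)-\mathcal{T}\in r^2\ell^{-2}N^{-1}\mathcal{S}_N .
$$
Therefore $f_\theta^E\in\ell^{b-2+\delta}\mathcal{S}_N$. In the same way,
$$
\partial_rh(\rho)-\partial_rh(\varrho)\in\ell^{2b-2}r^{-1}N^{-1}\mathcal{S}_N,\qquad\theta_r-\phi_r\in r^{-1}N^{-1}\mathcal{S}_N .
$$
We have $r^{-1}N^{-1}\le C\ell^{-b+\delta}$. So $f_r^E$ differs from $\mathcal{R}_\alpha$, taken at $\alpha=\mathcal{A}(\Sigma,\psi)$, by an element of $\ell^{b-2+\delta}\mathcal{S}_N$. Lemma \ref{symb} now gives
\begin{equation}\label{fE}
f_r^E,\ f_\theta^E\in\ell^{b-2+\delta}\mathcal{S}_N .
\end{equation}

\emph{Step 4: the viscous terms.} The radial derivative at fixed $\theta$ is $\partial_r-\theta_r\partial_\theta$, and $\theta_\psi\ge c/N$. So Cartesian derivatives of any $F\in\mathcal{S}_N$ obey
\begin{equation}\label{cost}
|\nabla^iF|\le C_i(N^3/r)^i\le C_i\,\ell^{-i(b+13\delta)}.
\end{equation}
We apply this to $\ell^\kappa\rho$ and to the polar components of $\ell^{1-b}u$. Let
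$$
f^V=\rho^{-1}\big(\mu\Delta u+\nabla((\mu+\lambda(\rho))\mathrm{div}u)\big).
$$
By (\ref{hyp}), (\ref{delta}) and $b\le1$,
$$
|f^V|+\ell^{b+13\delta}|\nabla f^V|\le C\ell^{\kappa(1-\beta)}\ell^{b-1}\ell^{-2b-26\delta}\le C\ell^{b-2+\delta}.
$$
Since $f=f^E-f^V$, this estimate, (\ref{fE}) and (\ref{cost}) prove (\ref{in2}).

Where $r$ is bounded below, $N$ and $\ell^{-1}$ are bounded, and so are all derivatives of $(\rho,u,f)$. The first formula in (\ref{rates}) is contained in (\ref{core2}). At a small fixed $\xi$ we have $|u|\ge|v|\ge c\tau^{b-1}$. Together with (\ref{in1}), this gives the second.
{\hfill$\square$\medskip}

\section{Proof of Theorem \ref{main}}\label{S4}
Let $\nu=\delta/4$. Choose $\gamma_0\in(1,\gamma_1]$ so that, for $1\le\gamma<\gamma_0$,
$$
1-b\le\nu,\qquad\gamma\kappa<2b .
$$
This is possible because $\delta$ does not depend on $\gamma$. Denote the solution of Proposition \ref{inner} by $(\rho^*,u^*,f^*)$. By (\ref{in2}),
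\begin{equation}\label{fs}
|f^*|\le C\ell^{-1+3\nu},\qquad|\nabla f^*|\le C\ell^{-3+3\nu}.
\end{equation}

Let $r_0$ be small. Let $\chi_0$ be a smooth cut-off equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. For small $T$ and $0\le t<T$, define
$$
\rho=\chi_0\rho^*+(1-\chi_0)\tilde\rho-\int_0^t\nabla\chi_0\cdot\rho^*u^*\,dt',\qquad\rho u=\chi_0\rho^*u^* .
$$
Then $\rho_t+\mathrm{div}(\rho u)=0$. The integral term is supported in $r_0\le r\le2r_0$, where it is at most $C(r_0)T$. So for small $T$, $\rho$ is within a factor $2$ of $\chi_0\rho^*+(1-\chi_0)\tilde\rho$. In particular $\rho\ge\frac12\min\{1,\tilde\rho\}$.

Define $f$ by the momentum equation. It equals $f^*$ in $B_{r_0}$ and vanishes outside $B_{2r_0}$. For $r\ge r_0$ it is bounded in $C^1$, uniformly for small $T$. All derivatives of $(\rho,u,f)$ are bounded away from $x=0$, so these functions extend smoothly to $t=T$ there. Thus $(\rho,u,f)$ is an imploding solution, and it satisfies (\ref{rates}).

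Interpolating in (\ref{fs}) and using $\ell\ge\tau$, we get
$$
\|f(\cdot,t)\|_{C^\nu}\le C(r_0)\,\tau^{-1+\nu}.
$$
Since $\ell\ge r^{1/b}$ and $b\ge1-\nu$, we also have $|f^*|\le Cr^{-(1-3\nu)/(1-\nu)}$. This function belongs to $L^{2+\nu}$ near the origin. Hence (\ref{force}) holds.

Finally, by (\ref{in1}), the energy density is at most $Cr^{-\gamma\kappa/b}|\log r|$ in $B_{2r_0}$, with $C$ independent of $r_0$. It vanishes outside this ball. As $\gamma\kappa<2b$, we can fix $r_0$ so that $\sup_t\mathcal{E}(t)\le\varepsilon/2$ for all small $T$. We then take $T$ so small that $C(r_0)T^\nu/\nu\le\varepsilon/2$. This gives (\ref{small}) and completes the proof.
{\hfill$\square$\medskip}

\end{document}
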